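\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,microtype}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainresult}{Theorem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\dd}{\mathrm d}
\newcommand{\LL}{\mathcal L}
\newcommand{\FF}{\mathcal F}
\newcommand{\DD}{\mathsf D}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\tube}[1]{\mathopen]#1\mathclose[}

\title[A subspace theorem for crystalline periods]
{A Subspace Theorem for Crystalline Periods and the Irrationality
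Exponents of Katz's $E_2$ and $p$-adic Beta Values}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Schmidt's subspace theorem, with its optimal exponent, for the
$p$-adic linear forms on the de Rham cohomology of an abelian variety
over a number field that are cut out by endomorphisms of its reductions.
The coefficients of these forms are crystalline periods, and finitely many
primes may be used at once. It follows that Katz's $p$-adic Eisenstein value
$E_2(E,\omega)$ has irrationality exponent two for every ordinary elliptic
curve without complex multiplication. The same holds for every
irrational value of Morita's beta function at $p$-integral rational
arguments, $p$ odd. Examples are $\Gamma_p(1/3)^3$ for $p\equiv2\pmod3$
and $\Gamma_p(1/4)^2$ for $p\equiv3\pmod4$. The proof combines a count of
analytic sections on the tube of an abelian subvariety of the special fiber
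with a separated-weight zero estimate on vector extensions of abelian
varieties of any dimension.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}\label{sec:intro}

Let $A$ be an abelian variety of dimension $g\ge1$ over a number field $K$,
and put $V=H^1_{\rm dR}(A/K)$. At a finite place $v$ of good reduction,
every endomorphism $\phi$ of the geometric special fiber induces an
operator $\phi^*$ on $V\otimes\overline K_v$. The entries of these operators
in a $K$-basis of $V$ are the crystalline periods of $A$ at $v$; the entries
of the Frobenius matrix are the first examples. This paper proves
approximation theorems of Roth and Schmidt type for them.

We normalize $|\cdot|_v$ to be the module of $K_v$, so that the product
formula holds, and extend it to $\overline K_v$. A basis of $V$ is fixed,
$\|\cdot\|_v$ is the maximum norm, and $H_K(y)=\prod_v\|y\|_v$.
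The irrationality exponent of $\xi\in K_v\setminus K$ is
\begin{equation}\label{eq:mu}
 \mu_K(\xi)=\sup\bigl\{\nu:\ |\xi-\beta|_v<H_K(1,\beta)^{-\nu}
 \text{ for infinitely many }\beta\in K\bigr\}.
\end{equation}
The box principle gives $\mu_K(\xi)\ge2$. The exponent is unchanged by
fractional linear transformations with coefficients in $K$.

Call a nonzero linear form on $V\otimes\overline K_v$ \emph{crystalline} if
its kernel is the kernel of an operator $\sum_i a_i\phi_i^*$, where the
$\phi_i$ are endomorphisms of the geometric special fiber and the
$a_i\in\overline K_v$ are algebraic over $\Q$. For instance, a left
eigenvector of the Frobenius matrix for a simple eigenvalue is a crystalline
form, since the corresponding projector is a polynomial in Frobenius with
algebraic coefficients.

\begin{mainresult}[Crystalline subspace theorem]\label{main:subspace}
Let $S$ be a nonempty finite set of finite places of good reduction. For each
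$v\in S$ let $\Lambda_{v,1},\ldots,\Lambda_{v,r_v}$ be linearly independent
crystalline forms at $v$, and let $\varepsilon>0$. The nonzero $y\in V$ with
\begin{equation}\label{eq:subspace}
 \prod_{v\in S}\prod_{j=1}^{r_v}\frac{|\Lambda_{v,j}(y)|_v}{\|y\|_v}
 \le H_K(y)^{-2g-\varepsilon}
\end{equation}
lie in finitely many proper subspaces of $V$. If
$\End(A_{\overline K})=\Z$, there is $c>0$ such that the left side of
\eqref{eq:subspace} is at least $cH_K(y)^{-2g-\varepsilon}$ for every
nonzero $y\in V$.
\end{mainresult}

The exponent $2g=\dim V$ is the one in the theorem of Schmidt and
Schlickewei for forms with algebraic coefficients
\cite{schmidt,schlickewei}. The next result shows that it cannot be lowered.
Let $E/K$ be an elliptic curve with a short Weierstrass equation, its
differential $\omega$, and $\eta=x\omega$. At a place of good ordinary
reduction the unit-root line is spanned by $\eta+\xi\omega$ for a unique
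$\xi\in K_v$. Up to a sign convention, $12\xi$ is the value $E_2(E,\omega)$ of
Katz's $p$-adic Eisenstein series \cite[Appendix~2]{katz}. It is the constant
that determines the canonical $p$-adic sigma function and enters the
$p$-adic height \cite{mst}.

\begin{mainresult}[Katz's $E_2$]\label{main:E2}
Let $E/K$ be an elliptic curve without complex multiplication over
$\overline K$, with good ordinary reduction at $v$. Then $E_2(E,\omega)\in K_v$
is transcendental and $\mu_K(E_2(E,\omega))=2$.
\end{mainresult}

Write $\Gamma_p$ for Morita's gamma function and
$B_p(r,s)=\Gamma_p(r)\Gamma_p(s)/\Gamma_p(r+s)$.

\begin{mainresult}[$p$-adic beta values]\label{main:beta}
Let $p$ be an odd prime and $r,s\in\Q\cap\Z_p$. Either $B_p(r,s)$ is rational,
or $\mu_\Q(B_p(r,s))=2$. The second case holds, and $B_p(r,s)$ is
transcendental, if $(p+1)r$ and $(p+1)s$ are integers and none of $r,s,r+s$ is
an integer. In particular,
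\[
 \mu_\Q\bigl(\Gamma_p(1/3)^3\bigr)=2\quad(p\equiv2\bmod3),\qquad
 \mu_\Q\bigl(\Gamma_p(1/4)^2\bigr)=2\quad(p\equiv3\bmod4).
\]
\end{mainresult}

Like Roth's theorem, these results are ineffective. They concern the linear
forms and numbers displayed. We do not determine the exponent of
$\Gamma_p(1/3)$ itself, or of an individual Frobenius entry of a general
abelian variety.

\subsection{Earlier work}
Andr\'e \cite[I.5.3]{andre} and Ancona and Fr\u a\c til\u a \cite{af}
formulated the $p$-adic period conjectures that govern these numbers. Andr\'e
derives the transcendence of values such as $\Gamma_5(1/3)$ and
$\Gamma_7(1/4)$ from his conjecture. The conjecture of \cite{af} is
used in \cite{sb,mohajer} to obtain conditional nonvanishing and transcendence
statements for $E_2(E,\omega)$. Our subject is the exact exponent of
approximation. The transcendence assertions above are the limiting case of
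the same argument, and no transcendence theorem is assumed.

The separated-weight method is due to OpenAI \cite{openai}, where it gives
$\mu(\pi)=2$. It was extended to logarithms of rational numbers by Liu, Jiang
and Zhang \cite{ljz}, to linear forms in such logarithms by G.~V.~Chudnovsky
\cite{chudnovsky}, and to real periods of CM elliptic curves by G.~V. and
D.~V.~Chudnovsky \cite{cc}. These papers treat archimedean numbers. In each
of them the analytic gain comes from many interpolation centers, produced by
the multiples of a logarithm or a period.

\subsection{One center and a tube}
We work with a single center, the origin. Suppose that a de Rham class
vanishes on an abelian subvariety $B$ of the special fiber, of dimension $b$.
It then has a single-valued primitive on the whole tube of $B$. Because $B$ is
proper and has trivial normal bundle, a section of the $L$th power of a line
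bundle on this tube has only $O(n^{g-b}L^b)$ independent coefficients to
precision $n$. A function on a polydisc has about $n^g$. For $n$ much larger
than $L$, this saving takes the place of the missing centers.

Even for one elliptic curve $E$, the useful $B$ is a graph in $E\times E$, so
the base must have dimension greater than one.
Proposition~\ref{prop:zero} is a zero estimate with separated weights over any
abelian variety. Its proof removes the additive variables one at a time by
differentiating along a single curve.

\subsection{Proof dependencies}
From \cite{openai} we take the weighted simplices of monomials and jets, the
reduction to curves on a weighted blowup, and the truncation of primitives.
The compactification by the linear system itself, with the resulting formula
for the degree of a curve, follows \cite{cc}. The auxiliary function is made
small by the box principle, as in Waldschmidt \cite{waldschmidt}. Counting
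sections through the normal bundle of a proper subvariety is a classical
device of formal geometry \cite{hartshorne,bost}. All of these steps are proved
here in the form required.

The results quoted without proof are the basic properties of rigid and
crystalline cohomology, Kleiman's theorem, Lazarsfeld's bound for Seshadri
constants of abelian varieties and, for Theorem~\ref{main:beta} only, Coleman's
formula for Frobenius on Fermat curves. Each is stated where it is used.

\section{Statement, scope, and proof structure}\label{sec:statement}

Put $d=[K:\Q]$ and $V_v=V\otimes K_v$, and fix an embedding $K\subset\C$.
Logarithms are natural and $0\in\N$. At a place of good reduction,
$\overline A_v$ is the special fiber over the residue field $k_v$.

For an abelian variety $B/k_v$, let $H^1(B)$ be its rigid cohomology with
coefficients in $K_v$, equipped with any norm. It agrees with crystalline
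cohomology tensored with $K_v$, and $H^1(\overline A_v)=V_v$ functorially in
$A$ \cite{bo,berthelot}. It has dimension $2\dim B$, a surjective homomorphism
induces an injection on $H^1$, and an endomorphism has rational trace on $H^1$.
For $B\subseteq\overline A_v$ we write $y|_B$ for the image of $y\in V_v$ in
$H^1(B)$.

\begin{theorem}[Classes that are small on subvarieties of the reductions]
\label{thm:core}
Let $S$ be a finite set of finite places of good reduction. For $v\in S$ and
$1\le k\le r_v$, let $B_{v,k}\subseteq\overline A_v$ be an abelian subvariety
of dimension $b_{v,k}$. Let
$c_{v,1}\ge\cdots\ge c_{v,r_v}\ge c_{v,r_v+1}=0$ be real numbers with
\begin{equation}\label{eq:kappa}
 \kappa:=\frac1g\sum_{v\in S}\sum_{k=1}^{r_v}
 (c_{v,k}-c_{v,k+1})\,b_{v,k}>1,
\end{equation}
and let $C_0\ge1$. There are a finite set $\Sigma$ of nonzero abelian
subvarieties of $A_\C$ and a number $W$ with the following property. If a
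nonzero $y\in V$ and an integer $w\ge W$ satisfy
\begin{equation}\label{eq:system}
 H_K(y)\le C_0e^{w},\qquad
 \bigl\|y|_{B_{v,k}}\bigr\|_v\le C_0e^{-c_{v,k}w}\|y\|_v
 \quad\text{for all }v,k,
\end{equation}
then $y$ restricts to zero on some member of $\Sigma$.
\end{theorem}

For a single subvariety of dimension $b$, condition \eqref{eq:kappa} reads
$c>g/b$. This is Dirichlet's exponent for $2b$ linear forms in $2g$ variables.
Keeping $y$ fixed and letting $w$ grow gives the exact case.

\begin{corollary}\label{cor:exact}
If $y\in V$ vanishes on a nonzero abelian subvariety of $\overline A_v$, then
it vanishes on a nonzero abelian subvariety of $A_\C$.
\end{corollary}

\subsection{How the estimates fit together}
Take one subvariety, and suppose that there are solutions $(y_i,w_i)$,
$1\le i\le m$, with rapidly increasing $w_i$. We adjoin a variable $X_i$ of
weight $w_i$ for a primitive of each $y_i$, and use polynomials of weighted
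degree at most $H$. Let $\delta>0$ be small. The tube count produces a
polynomial whose Taylor coefficients along nearby single-valued primitives are
negligible up to weight about $(1-\delta+\delta b/g)H$. The zero estimate
produces a nonzero coefficient along the primitives of the $y_i$, of weight
less than $(1-\delta)H$. In the extreme case this algebraic number has
archimedean size $e^{\delta H}$ and $v$-adic size $e^{-c\delta bH/g}$. The
product formula then gives $c\le g/b$.

\subsection{Differentials and local coordinates}\label{subsec:forms}
Choose a very ample line bundle on $A$ and finitely many sections without a
common zero, the first of which is nonzero at the origin. Their nonvanishing
loci $U_0,U_1,\ldots$ form an affine cover. Represent $y\in V$ by a
\v Cech--de Rham cocycle depending linearly on $y$. This consists of closed
forms $\omega_{a,y}$ on $U_a$ and an additive cocycle of functions $f_{aa',y}$
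on $U_a\cap U_{a'}$ with
\[
 \omega_{a,y}-\omega_{a',y}=\dd f_{aa',y}.
\]
The notation extends by linearity to $V\otimes\C$ and $V_v$. Passing to a power
of the bundle and of its sections, we obtain a very ample $\LL$ and sections
$s_a$ such that $U_a=\{s_a\ne0\}$ and
\begin{equation}\label{eq:poles}
 s_af_{aa',y}\ \text{ is a regular section of $\LL$ on }U_{a'}
 \quad\text{for all }a,a',y.
\end{equation}
Put $\Delta=(\LL^g)$.

Choose local parameters $t_1,\ldots,t_g$ at the origin such that each $s_0t_j$
is a global section of $\LL$ over $K$. By Eisenstein's theorem, after dividing
the $t_j$ by a suitable integer, the expansion of $\omega_{0,y}$ in $t$ has
coefficients in $\mathcal O_K$ whenever the coordinates of $y$ are in
$\mathcal O_K$. Let $\ell_y(t)$ be the formal primitive of $\omega_{0,y}$ with
$\ell_y(0)=0$. For such $y$, Euler's identity for homogeneous polynomials gives
\begin{equation}\label{eq:denominator}
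 |\mathbf n|\cdot[t^{\mathbf n}]\,\ell_y\in\mathcal O_K
 \qquad(\mathbf n\in\N^g).
\end{equation}

\section{A separated-weight zero estimate on vector extensions}
\label{sec:zero}

In this section the ground field is $\C$.

\subsection{The extension, its frame, and its filtration}
Let $y_1,\ldots,y_m\in V\otimes\C$. Glue the charts $U_a\times\mathbb A^m$, with
fiber coordinates $X_{a,i}$, by $X_{a,i}=X_{a',i}+f_{aa',y_i}$. Call the
resulting variety $G$. Write $X_i=X_{0,i}$, and let $o$ be the point $X=0$
above the origin.

The forms $\dd X_{a,i}-\omega_{a,y_i}$ glue to a closed regular form on $G$.
We denote it by $\dd u_i$, because near $o$ it is the differential of
\[
 u_i=X_i-\ell_{y_i}(t).
\]
Together with a basis $\dd z_1,\ldots,\dd z_g$ of invariant forms on $A$, these
forms trivialize the cotangent bundle of $G$. The dual vector fields
$D_1,\ldots,D_g,\partial_1,\ldots,\partial_m$ commute, and
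$\partial_i=\partial/\partial X_{a,i}$ in every chart.

Give $X_{a,i}$ a positive integral weight $w_i$. The vector fields do not
increase the weighted degree of a polynomial in the $X_{a,i}$ with coefficients
regular on $U_a$. Let $\FF(L,H)$ be the space of regular functions $F$ on
$U_0\times\mathbb A^m$ such that, for every $a$, the function
$F_a=(s_0/s_a)^LF$ is such a polynomial of weighted degree at most $H$. For any
monomial order, the leading coefficient of $s_0^LF$ is independent of the chart,
so it is a global section of $\LL^L$. Hence
\begin{equation}\label{eq:dimension}
 \dim\FF(L,H)\le\frac{\Delta L^g}{g!}N(H),\qquad
 N(H):=\#\{\alpha\in\N^m:w\cdot\alpha\le H\}
 \sim\frac{H^m}{m!\prod_iw_i}.
\end{equation}

Given $T>0$ and $0<\theta<1$, put
\[
 \rho_0=\frac1T,\qquad \rho_i=\frac{w_i}{\theta H}\quad(1\le i\le m).
\]
The \emph{order} of $t^{\mathbf n}u^\beta$ is
$\rho_0|\mathbf n|+\sum_i\rho_i\beta_i$. The order of a function at $o$ is the
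least order of a monomial in its expansion. The \emph{cost} of
$\DD=D^{\mathbf n}\partial^\beta$ is given by the same expression. Since all
$t_j$ have the same order, one may replace $t$ by $z$ in the definition. Thus
$\DD$ lowers the order at $o$ by at most its cost.

Measure the periods of $A$ by the Hermitian form of $\LL$. For each nonzero
period of squared length at most $4R/\pi$, take the smallest abelian subvariety
whose Lie algebra contains it. These subvarieties form a finite set
$\Sigma(R)$, which does not depend on the $y_i$ or the $w_i$.

\begin{proposition}[Zero estimate]\label{prop:zero}
Let $\theta,\sigma\in(0,1)$ be rational, and let $L,T,H$ be positive integers
such that $H/w_i$ and $\theta H/w_i$ are integers and $H/w_i\le L$ for all $i$.
Put $R=T/L$ and assume
\begin{gather}
 (1-\sigma)^{m+g}\theta^mR^g>\binom{m+g}{g}\Delta,\qquad
 \sigma R>2\Delta,\label{eq:volume}\\
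 \frac{H}{Tw_1}+\frac1\theta\sum_{i=2}^m\frac{w_{i-1}}{w_i}\le\frac\sigma2.
 \label{eq:separation}
\end{gather}
Assume that no $y_i$ vanishes on a member of $\Sigma(R)$. Then every nonzero
$F\in\FF(L,H)$ has order less than $1$ at $o$.
\end{proposition}

We keep these hypotheses until the end of the section. By
\eqref{eq:separation}, $\rho_0<\rho_1<\cdots<\rho_m$.

\subsection{A curve with excess contact}
Consider an irreducible curve through $o$ in $U_0\times\mathbb A^m$. Let $Z$ be
its smooth projective model and $q:Z\to A$ the projection. For $P\in Z$, choose
$a$ with $q(P)\in U_a$ and put
\[
 e_P=\max\Bigl\{0,\ \max_i\frac{-H\ord_PX_{a,i}}{w_i}\Bigr\}.
\]
This integer does not depend on $a$. Define
\[
 \mathcal M=q^*\LL^L\Bigl(\sum_Pe_PP\Bigr),\qquad
 \chi_P=\min_{i,j}\Bigl\{\frac{\ord_Pt_j}{\rho_0},
 \frac{\ord_Pu_i}{\rho_i}\Bigr\},\qquad
 \chi=\sum_{P\mapsto o}\chi_P,
\]
where $\chi_P$ is defined for $P$ above $o$ and the zero germ has infinite
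order. A function of order at least $\lambda$ at $o$ vanishes to order at least
$\lambda\chi_P$ at such a point.

\begin{lemma}\label{lem:curve}
There is a curve as above with $\deg\mathcal M<(1-\sigma)\chi$.
\end{lemma}

\begin{proof}
By \eqref{eq:poles}, the space $\FF(L,H)$ contains $1$, the $X_i$, and all
$s/s_0$ with $s\in H^0(A,\LL)$. It therefore embeds $U_0\times\mathbb A^m$ as an
affine chart of a projective variety $Y$ of dimension $n=m+g$. The $k$th graded
piece of the homogeneous coordinate ring of $Y$ lies in $\FF(kL,kH)$. Thus
\eqref{eq:dimension} gives
\[
 \deg Y\le\binom ng\frac{\Delta L^gH^m}{\prod_iw_i}.
\]
Let $I$ be the ideal cosupported at $o$ whose completion is generated by the
$t_j^T$ and the $u_i^{\theta H/w_i}$. Its multiplicity is
$e(I)=T^g(\theta H)^m/\prod_iw_i$. On the blowup of $I$, let $\mathcal H$ be the
pullback of the hyperplane class and $\mathcal E$ the exceptional divisor. By
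\eqref{eq:volume},
\[
 \bigl(\mathcal H-(1-\sigma)\mathcal E\bigr)^n
 =\deg Y-(1-\sigma)^ne(I)<0.
\]
A nef class has nonnegative top self-intersection, by Kleiman's theorem
\cite[Theorem~1.4.9]{lazarsfeld}. Some irreducible curve therefore has negative
degree against this class. It must meet $\mathcal E$. It is not contained in
$\mathcal E$, because $-\mathcal E$ is relatively ample. Hence it is the strict
transform of a curve through $o$, and its degree against $\mathcal E$ is $\chi$.

It remains to show that its degree against $\mathcal H$ is $\deg\mathcal M$.
For $F\in\FF(L,H)$, the restriction of $s_0^LF$ to $Z$ is a regular section of
$\mathcal M$. By \eqref{eq:poles} and $H/w_i\le L$, the functions
$(s_a/s_0)^L$ and $(s_a/s_0)^LX_{a,i}^{H/w_i}$ belong to $\FF(L,H)$. At each
$P\in Z$, one of them gives a generator of $\mathcal M$. So $\mathcal M$ is the
pullback of the hyperplane bundle.
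\end{proof}

\begin{lemma}\label{lem:transverse}
On the curve of Lemma~\ref{lem:curve}, none of the forms $\dd u_i$ vanishes
identically.
\end{lemma}

\begin{proof}
Suppose first that $q$ is constant. Then $t=0$ and $u_i=X_i$ on $Z$, and some
$X_i$ is nonconstant. It has as many zeros as poles, so
$\chi\le\theta\sum_Pe_P\le\deg\mathcal M$. This contradicts
Lemma~\ref{lem:curve}.

Thus $q(Z)$ is a curve through the origin. Let $A'$ be the abelian subvariety
that it generates, and let $k$ be the degree of $Z\to q(Z)$. Then
\[
 Lk\,(\LL\cdot q(Z))\le\deg\mathcal M<\chi
 \le Tk\operatorname{mult}_0q(Z).
\]
The Seshadri constant of $(A',\LL)$ is therefore less than $R$. That constant is
at least $\pi/4$ times the least squared length of a nonzero period of $A'$
\cite[Theorem~5.3.6]{lazarsfeld}. Hence $A'$ contains a member of $\Sigma(R)$,
and no $y_i$ vanishes on $A'$.

The Jacobian of $Z$ maps onto $A'$, so $q^*y_i\ne0$. Consequently
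$q^*\omega_{0,y_i}$ is not the differential of a rational function on $Z$. In
particular it is not $\dd X_i$.
\end{proof}

\subsection{Removing the additive variables}
\begin{proof}[Proof of Proposition~\ref{prop:zero}]
Suppose that $F\ne0$ has order at least $1$ at $o$, and let $Z$ be the curve just
found. Say that a function has \emph{index at least $\lambda$} if all its
derivatives of cost less than $\lambda$ vanish on $Z$.

We first show that $F$ has index at least $\sigma$. Otherwise take $\DD$ of least
cost with $\DD F|_Z\ne0$; its cost is less than $\sigma$. All lower derivatives
vanish on $Z$, so Leibniz's rule gives $s_0^L\DD F=s_a^L\DD F_a$ on $Z$ whenever
$U_a$ meets $q(Z)$. Each $\DD F_a$ has regular coefficients and weighted degree
at most $H$. Thus $s_0^L\DD F$ is a nonzero regular section of $\mathcal M$. It
has at least $(1-\sigma)\chi$ zeros above $o$, contrary to
Lemma~\ref{lem:curve}.

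Now let $F'\in\FF(L,H)$ be independent of $X_{k+1},\ldots,X_m$ and have index at
least $\lambda$. We claim that $\partial_kF'$ has index at least
$\lambda-\rho_{k-1}$. Let $\DD$ have cost less than $\lambda-\rho_{k-1}$. Then
$\DD F'$ vanishes on $Z$, and so does its differential:
\[
 \sum_{j=1}^g(D_j\DD F')\,\dd z_j+\sum_{i=1}^k(\partial_i\DD F')\,\dd u_i=0
 \qquad\text{on }Z.
\]
The operators $D_j\DD$, and $\partial_i\DD$ for $i<k$, have cost less than
$\lambda$. Only the term $(\partial_k\DD F')\,\dd u_k$ remains, and
Lemma~\ref{lem:transverse} proves the claim.

Starting from $F$, differentiate with respect to $X_m$ as many times as the
degree in $X_m$, which is at most $H/w_m$. The result is nonzero and independent
of $X_m$. Continue with $X_{m-1},\ldots,X_1$. By the claim and
\eqref{eq:separation}, the total loss of index is at most
\[
 \sum_{k=1}^m\frac H{w_k}\rho_{k-1}\le\frac\sigma2.
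\]
We arrive at a nonzero section of $\LL^L$ on $A$ whose multiplicity at the
origin is at least $\sigma T/2>L\Delta$. But its divisor has degree $L\Delta$ in
the embedding given by $\LL$, and a multiplicity cannot exceed the degree.
\end{proof}

\section{Primitives and sections on a tube}\label{sec:tube}

Fix a place $v$ of good reduction, a uniformizer $\varpi$ of $K_v$, and an
abelian subvariety $B\subseteq\overline A_v$ of dimension $b$. Extend $\LL$ to
the abelian scheme over $\mathcal O_v$. This gives $v$-adic norms on all its
powers.

The tube $\tube B$ is the rigid analytic open subset of $A_{K_v}$ consisting of
the points that reduce into $B$. We recall its local description, which is
Berthelot's weak fibration theorem; see \cite[Chapter~2]{lestum}. On a small
affine open subset of the formal abelian scheme, lift equations of $B$ to
functions $f_1,\ldots,f_{g-b}$ forming part of a system of \'etale coordinates.
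Their zero locus $\mathcal B$ is a smooth formal lift of an open part of $B$.
Over this part, the tube is the product of the generic fiber of $\mathcal B$
with the open unit polydisc in the coordinates $f_j$.

For $|\varpi|_v\le\varrho<1$, the conditions $|f_j|_v\le\varrho$ do not depend
on the lifts. Write $\|\cdot\|_{\rm out}$ and $\|\cdot\|_{\rm in}$ for the
supremum norms on the quasi-compact subsets given by
$\varrho=|\varpi|_v^{1/2}$ and $\varrho=|\varpi|_v$, respectively. We call the
second subset the \emph{inner tube}. It is a neighborhood of the origin.

\begin{lemma}[Single-valued primitives]\label{lem:primitive}
If $y\in V_v$ and $y|_B=0$, then $\ell_y$ is the Taylor series of a meromorphic
function $h_y$ on $\tube B$ such that $s_0h_y$ is an analytic section of $\LL$.
Moreover $\|s_0h_y\|_{\rm out}\le C\|y\|_v$, with $C$ independent of $y$.
\end{lemma}

\begin{proof}
Since $B$ is proper, $H^1(B)$ is the first de Rham cohomology group of
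$\tube B$, and $y\mapsto y|_B$ is restriction to this open set. That group
classifies $\mathcal O$-torsors with integrable connection. Thus the torsor
defined by the cocycle of $y$ has a horizontal section on the tube. In other
words, there are analytic functions $h_a$ on $U_a\cap\tube B$ with
$\dd h_a=\omega_{a,y}$ and $h_a-h_{a'}=f_{aa',y}$. Subtract a common constant so
that $h_0$ vanishes at the origin, and take $h_y=h_0$. By \eqref{eq:poles},
$s_0h_y$ is analytic on the whole tube. Make these choices for a basis of the
kernel of restriction and extend linearly. Quasi-compactness gives the bound.
\end{proof}

\begin{lemma}[Counting sections]\label{lem:count}
For $L\ge1$ and $n\ge0$, let $M_n$ be the group of analytic sections $s$ of
$\LL^L$ on $\tube B$ with $\|s\|_{\rm out}\le1$ and
$\|s\|_{\rm in}\le|\varpi|_v^n$. There is $C$, independent of $L$ and $n$, such
that
\[
 \log[M_0:M_n]\le Cn^{g-b+1}L^b.
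\]
\end{lemma}

\begin{proof}
The inner tube has a smooth formal model with local coordinate rings
$\mathcal O(\mathcal B)\langle f/\varpi\rangle$. Its special fiber $\mathcal T$
is a bundle of affine spaces over $B$, with fiber coordinates $f_j/\varpi$. A
second choice of lifts has the form $f'=Jf+\varpi h$, with a matrix $J$ and a
vector $h$ of regular functions. The fiber coordinates therefore change
affinely, and the linear part $J|_B$ is a transition matrix of the conormal
bundle $\mathcal N^\vee$ of $B$ in $\overline A_v$. This bundle is trivial,
because $B$ is an abelian subvariety.

For $s\in M_n$, reduce $\varpi^{-n}s$ to a section of $\LL^L$ on $\mathcal T$.
The kernel of this map is $M_{n+1}$. Locally write
$s=\sum_{\mathbf j}s_{\mathbf j}f^{\mathbf j}$, with coefficients on the generic
fiber of $\mathcal B$. The outer bound says
$\|s_{\mathbf j}\|\le|\varpi|_v^{-|\mathbf j|/2}$. The coefficient of
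$(f/\varpi)^{\mathbf j}$ in $\varpi^{-n}s$ thus has norm at most
$|\varpi|_v^{|\mathbf j|/2-n}$. It reduces to zero when $|\mathbf j|>2n$.

The reduced section consequently has degree at most $2n$ on the fibers of
$\mathcal T$. Filter such sections by degree. The graded piece of degree $j$
embeds in $H^0(B,\LL^L\otimes\operatorname{Sym}^j\mathcal N^\vee)$. Since
$\mathcal N^\vee$ is trivial of rank $g-b$,
\[
 \dim_{k_v}M_n/M_{n+1}\le\binom{2n+g-b}{g-b}h^0(B,\LL^L).
\]
Finally $h^0(B,\LL^L)=O(L^b)$, and summation proves the lemma.
\end{proof}

\section{Parameters and the auxiliary polynomial}\label{sec:auxiliary}

We begin the proof of Theorem~\ref{thm:core}. In this section and the next, $C$
and the implied constants depend only on the data of that theorem and on the
fixed choices of Sections~\ref{subsec:forms} and~\ref{sec:tube}. They do not
depend on $m$, the $y_i$, the $w_i$, or $H$.

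\subsection{The parameter choice}
Put $c_*=\sum_{v\in S}c_{v,1}$. Since $b_{v,k}\le g$, we have
$c_*\ge\kappa>1$. Choose a rational $\delta\in(0,1/4]$ with
\begin{equation}\label{eq:gap}
 \gamma_0:=(\kappa-1)\delta-3c_*\delta^2>0,
\end{equation}
and set
\[
 \theta=1-\delta,\qquad \sigma=\delta^2,\qquad
 a_{v,k}=1-\delta\,\frac{g-b_{v,k}}g-3\delta^2\in(0,1).
\]
For a large integer $m$ put
\[
 Q=\bigl\lceil\exp\bigl((\delta+2\delta^2)m/g\bigr)\bigr\rceil,\qquad
 R=\frac Q{2m^2}.
\]
The inequality $1-x\le e^{-x}$ gives
\begin{equation}\label{eq:few}
 a_{v,k}^m\,Q^{g-b_{v,k}}\le2^ge^{-\delta^2m}.
\end{equation}
For $\delta\le1/4$ one has
$\log(1-\delta)+\log(1-\delta^2)\ge-\delta-\frac74\delta^2$. Hence
$(1-\sigma)^m\theta^mQ^g\ge e^{\delta^2m/4}$, and \eqref{eq:volume} holds for all
large $m$. Fix $m$ so that \eqref{eq:volume} holds and $Q\ge m^2$. Two further
lower bounds on $m$ will appear, in Lemma~\ref{lem:auxiliary} and at the end of
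Section~\ref{sec:contradiction}. They involve only the fixed constants and
$\delta$.

We prove Theorem~\ref{thm:core} with $\Sigma=\Sigma(R)$. Suppose that it fails
for every $W$. We can then choose, one after another, solutions
$(y_1,w_1),\ldots,(y_m,w_m)$ of \eqref{eq:system} such that no $y_i$ vanishes on
a member of $\Sigma$ and
\begin{equation}\label{eq:weights}
 w_1\ge Q,\qquad
 \frac{m^2}{w_1}+\frac1\theta\sum_{i=2}^m\frac{w_{i-1}}{w_i}\le\frac\sigma2.
\end{equation}
The system \eqref{eq:system} is invariant under scaling of $y$. By the
finiteness of the class group and Dirichlet's unit theorem, we may assume that
the coordinates of $y_i$ lie in $\mathcal O_K$ and that all their complex
conjugates have modulus at most $Ce^{w_i/d}$. Write $\ell_i=\ell_{y_i}$.

Finally choose $H$ so that
\[
 L=H/Q,\qquad T=H/m^2,\qquad H/w_i,\qquad \theta H/w_i
\]
are integers, and so large that $L\ge m$ and
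$N(a_{v,k}H)\le2a_{v,k}^mN(H)$ for all $v,k$. Then $H/w_i\le L\le T$. For
$\beta\in\N^m$ write $\tau_\beta=w\cdot\beta/H$.

\subsection{Nearby classes with single-valued primitives}
Fix $v\in S$. By \eqref{eq:system} and $\|y_i\|_v\le1$, there are classes
$y_i^{(k)}\in V_v$ with
\[
 y_i^{(k)}|_{B_{v,k}}=0,\qquad \|y_i-y_i^{(k)}\|_v\le Ce^{-c_{v,k}w_i}.
\]
Let $\ell_i^{(k)}$ be their formal primitives, and put $\ell_i^{(0)}=\ell_i$.

Choose a closed polydisc $|t_j|_v\le\varrho_v$ about the origin, with
$\varrho_v\in|K_v^\times|_v$ and $\varrho_v<1$, that lies in $U_0$ and in the
inner tube of every $B_{v,k}$. Let $|\cdot|_v^*$ be its Gauss norm. By
\eqref{eq:denominator}, the operator norm of $y\mapsto\ell_y$ tends to zero with
$\varrho_v$. We may therefore choose $\varrho_v$, in terms of the fixed data
alone, so that
\begin{equation}\label{eq:nearby}
 |\ell_i^{(k)}|_v^*\le1\quad(0\le k\le r_v),\qquad
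 |\ell_i^{(k-1)}-\ell_i^{(k)}|_v^*\le e^{-c_{v,k}w_i}\quad(1\le k\le r_v).
\end{equation}
The second inequality uses the monotonicity of the $c_{v,k}$. For a polynomial
$F(t,X)$ define series $F_{v,k,\beta}$ by
\[
 F\bigl(t,u+\ell^{(k)}(t)\bigr)=\sum_\beta F_{v,k,\beta}(t)\,u^\beta.
\]

\begin{lemma}[The auxiliary polynomial]\label{lem:auxiliary}
If $m$ is large enough, there is a nonzero $F\in\Z[t,X]$, of degree at most $L$
in $t$ and weighted degree at most $H$ in $X$, whose coefficients have absolute
value at most $e^T$, such that
\begin{equation}\label{eq:imposed}
 |F_{v,k,\beta}|_v^*\le e^{-c_*H}
 \qquad(v\in S,\ 1\le k\le r_v,\ \tau_\beta\le a_{v,k}).
\end{equation}
\end{lemma}

\begin{proof}
There are at least $N(H)L^g/g!$ admissible monomials. The number of
polynomials with integer coefficients in $[0,e^T]$ thus has logarithm at least
\begin{equation}\label{eq:pigeons}
 \frac{N(H)HL^g}{g!\,m^2}.
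\end{equation}

Fix $v,k,\beta$. An admissible monomial has total degree at most $H/w_1\le L$ in
$X$. Therefore $s_0^{2L}F_{v,k,\beta}$ is an integer combination of products of
$2L$ factors chosen among $s_0$, the $s_0t_j$, and the $s_0\ell_i^{(k)}$. By
Lemma~\ref{lem:primitive} it is the expansion of an analytic section of
$\LL^{2L}$ on $\tube{B_{v,k}}$. This section depends additively on $F$ and has
outer norm at most $C^L$. After multiplication by $\varpi^{n_0}$, with a fixed
$n_0=O(L)$, it lies in the group $M_0$ of Lemma~\ref{lem:count} for $\LL^{2L}$.

The norm of $s_0$ is bounded below on our polydisc. Hence there is $n=O(H)$ such
that \eqref{eq:imposed} holds as soon as this multiple lies in $M_n$. By
Lemma~\ref{lem:count},
\[
 \log[M_0:M_n]\le CH^{g-b_{v,k}+1}L^{b_{v,k}}=CHL^gQ^{g-b_{v,k}}.
\]
For given $v,k$ there are at most $2a_{v,k}^mN(H)$ indices $\beta$ in
\eqref{eq:imposed}. By \eqref{eq:few}, the number of possible systems of residue
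classes has logarithm at most $CN(H)HL^ge^{-\delta^2m}$. For large $m$ this is
less than \eqref{eq:pigeons}. Two distinct polynomials then give the same
classes, and we take their difference.
\end{proof}

\section{Estimates for one coefficient and the final contradiction}
\label{sec:contradiction}

The $t_j$ are algebraically independent functions on $A$. By \eqref{eq:poles},
the polynomial $F$ of Lemma~\ref{lem:auxiliary} is therefore a nonzero element
of $\FF(2L,H)$. We have $T/(2L)=R$, and \eqref{eq:weights} gives
\eqref{eq:separation}. Proposition~\ref{prop:zero}, with $2L$ in place of $L$,
shows that $F$ has order less than $1$ at $o$. Choose a monomial of least order
in its expansion, and let
\[
 \zeta=[t^{\mathbf n}u^\beta]\,F\bigl(t,u+\ell(t)\bigr)\in K^\times
\]
be its coefficient. Then $|\mathbf n|<T$ and $\tau:=\tau_\beta<\theta$.

\begin{lemma}[The places outside $S$]\label{lem:arithmetic}
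One has $\sum_{v\notin S}\log|\zeta|_v\le(1-\tau)H+O(H/m)$.
\end{lemma}

\begin{proof}
Let $\widetilde\ell_i$ be the sum of the terms of $\ell_i$ of degree at most
$n_i=\lfloor\rho_i/\rho_0\rfloor$. Each omitted term has order strictly greater
than that of $u_i$. Replacing $\ell$ by $\widetilde\ell$ therefore leaves the
terms of least order unchanged. If $F=\sum_\alpha P_\alpha(t)X^\alpha$, this
gives
\begin{equation}\label{eq:zeta}
 \zeta=\sum_{\alpha\ge\beta}\binom\alpha\beta
 [t^{\mathbf n}]\,P_\alpha(t)\,\widetilde\ell(t)^{\alpha-\beta}.
\end{equation}
By \eqref{eq:denominator}, the integer
$\mathcal D=\prod_i\lcm(1,\ldots,n_i)^{H/w_i}$ satisfies
$\mathcal D\zeta\in\mathcal O_K$. Chebyshev's bound
$\lcm(1,\ldots,n)\le e^{2n}$ gives $\log\mathcal D\le2mT/\theta$. The finite
places outside $S$ thus contribute at most $d\log\mathcal D=O(H/m)$.

Now fix a complex embedding of $K$. Measure a series by the sum of the moduli of
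its terms on a fixed small polydisc, on which the primitives of the basis of $V$
converge absolutely. This norm is submultiplicative, and $\widetilde\ell_i$ has
norm at most $Ce^{w_i/d}$. In \eqref{eq:zeta} we have $|\alpha|\le L$ and
$w\cdot(\alpha-\beta)\le(1-\tau)H$. There are at most $2^{L+m}\le4^L$ indices
$\alpha$, each binomial coefficient is at most $2^L$, and $P_\alpha$ has norm
$e^{O(T)}$. Extracting a coefficient of degree less than $T$ costs a further
factor $e^{O(T)}$. Hence this conjugate of $\zeta$ has modulus at most
$\exp((1-\tau)H/d+O(T))$. Multiply over the $d$ embeddings.
\end{proof}

\begin{lemma}[The places in $S$]\label{lem:analytic}
For $v\in S$,
\[
 \log|\zeta|_v\le
 -H\sum_{k=1}^{r_v}(c_{v,k}-c_{v,k+1})(a_{v,k}-\tau)+O(T).
\]
\end{lemma}

\begin{proof}
Drop the index $v$. For $0\le k\le r$ and $x\ge0$ put
\[
 \Phi_k(x)=\sum_{j=k+1}^r(c_j-c_{j+1})\max(a_j-x,0).
\]
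We prove by descending induction on $k$ that
\begin{equation}\label{eq:induction}
 |F_{k,\gamma}|^*\le e^{-H\Phi_k(\tau_\gamma)}
 \qquad\text{for all }\gamma\in\N^m.
\end{equation}
For $k=r$ this follows from \eqref{eq:nearby}, since $F$ has integer
coefficients and $\Phi_r=0$.

Assume \eqref{eq:induction} for some $k\ge1$. The function $\Phi_{k-1}$ is at
most $c_*$, and it agrees with $\Phi_k$ on $[a_k,\infty)$. Using
\eqref{eq:imposed} when $\tau_\gamma\le a_k$, and \eqref{eq:induction} otherwise,
we obtain $|F_{k,\gamma}|^*\le e^{-H\Phi_{k-1}(\tau_\gamma)}$ for all $\gamma$.
Taylor's formula gives
\[
 F_{k-1,\gamma}=\sum_{\gamma'\ge\gamma}\binom{\gamma'}\gamma
 F_{k,\gamma'}\,\bigl(\ell^{(k-1)}-\ell^{(k)}\bigr)^{\gamma'-\gamma}.
\]
By \eqref{eq:nearby}, the term indexed by $\gamma'$ has norm at most
\[
 \exp\bigl(-H\Phi_{k-1}(\tau_{\gamma'})
 -Hc_k(\tau_{\gamma'}-\tau_\gamma)\bigr)
 \le e^{-H\Phi_{k-1}(\tau_\gamma)},
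\]
because $\Phi_{k-1}$ has Lipschitz constant at most $c_k$. The ultrametric
inequality completes the induction.

Finally $\zeta=[t^{\mathbf n}]F_{0,\beta}$, so
$|\zeta|_v\le\varrho_v^{-T}e^{-H\Phi_0(\tau)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
We have $a_{v,k}-\tau=\delta b_{v,k}/g+(\theta-\tau)-3\delta^2$ and
$1-\tau=\delta+(\theta-\tau)$. The product formula and the last two lemmas give
\begin{align*}
 0=\frac1H\sum_v\log|\zeta|_v
 &\le\delta+(\theta-\tau)-\kappa\delta-c_*(\theta-\tau)+3c_*\delta^2+O(1/m)\\
 &\le-\gamma_0+O(1/m).
\end{align*}
Here we used $c_*>1$, $\tau<\theta$, and \eqref{eq:gap}. The implied constant is
independent of $m$. For $m$ large enough this is a contradiction.
\end{proof}

\section{From abelian subvarieties to linear forms}\label{sec:forms}

A crystalline form involves algebraic scalars. We absorb them by passing to a
power of $A$. Let $\vartheta_1,\ldots,\vartheta_d$ be a $\Q$-basis of $K$, and
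for $y\in V$ put
\[
 y'=(\vartheta_1y,\ldots,\vartheta_dy)\in H^1_{\rm dR}(A^d/K).
\]
The heights of $y'$ and $y$ differ by a constant factor, as do their norms at
each place. Let $\mathcal R$ be the opposite algebra of
$\End(\overline A_v)\otimes\Q$. Then $\mathcal R\otimes_\Q K$ acts on $V_v$.

\begin{lemma}\label{lem:scalars}
Let $\psi_1,\ldots,\psi_k\in\mathcal R\otimes K$ have a common kernel of
codimension $k$ in $V_v$. There are an abelian subvariety
$B\subseteq\overline A_v^{\,d}$ of dimension $dk/2$ and a constant $C$ such that
\[
 \bigl\|y'|_B\bigr\|_v\le C\max_j\|\psi_jy\|_v\qquad(y\in V).
\]
\end{lemma}

\begin{proof}
For $\psi=\sum_i\phi_i\otimes\vartheta_i$, let
$f_\psi=(\phi_1,\ldots,\phi_d):\overline A_v\to\overline A_v^{\,d}$. After
multiplying the $\psi_j$ by an integer, all $f_{\vartheta_l\psi_j}$ are
homomorphisms. Their sum is a homomorphism
$f:\overline A_v^{\,dk}\to\overline A_v^{\,d}$. Let $B$ be its image.

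For an embedding $\iota:K\to\overline K_v$ and $x\in V\otimes\overline K_v$,
write
\[
 \psi^\iota=\sum_i\iota(\vartheta_i)\phi_i^*,\qquad
 x^{[\iota]}=\bigl(\iota(\vartheta_i)x\bigr)_{1\le i\le d}.
\]
Then $f_\psi^*x^{[\iota]}=\psi^\iota x$, and hence
\begin{equation}\label{eq:components}
 f^*x^{[\iota]}=\bigl((\psi_j^\iota x)^{[\iota]}\bigr)_{1\le j\le k}.
\end{equation}
Take for $\iota$ the inclusion $K\subset K_v$. Since $H^1(B)$ injects into
$H^1(\overline A_v^{\,dk})$, this proves the inequality.

The matrix $(\iota(\vartheta_i))$ is invertible, so
$(V\otimes\overline K_v)^d$ is the direct sum over $\iota$ of the spaces of
vectors $x^{[\iota]}$. By \eqref{eq:components}, the rank $2\dim B$ of $f^*$ is
the sum over $\iota$ of the codimensions of $\bigcap_j\ker\psi_j^\iota$.

The algebra $\mathcal R\otimes K$ is semisimple, so the left ideal generated by
the $\psi_j$ is generated by an idempotent $\psi_0$. The codimension at $\iota$
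is then the trace of $\psi_0^\iota$. Elements of $\mathcal R$ have rational
traces, so these numbers are the conjugates of a single element of $K$. One of
them equals $k$, and therefore all do.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:subspace}]
We may replace $K$ by a finite extension that is Galois over $\Q$, and $S$ by
the set of all places above it. At each place above $v$ we identify an algebraic
closure of the completion with $\overline K_v$ and keep the same forms. For the
original vectors $y$, both sides of \eqref{eq:subspace} are raised to the degree
of the extension. Taking the extension large enough, we may assume that all
endomorphisms involved are defined over the residue fields, and that each
$\Lambda_{v,j}$ has the same kernel as an element $\psi_{v,j}$ of the
corresponding algebra $\mathcal R\otimes K$. We may also scale the forms down so
that $|\Lambda_{v,j}(y)|_v\le\|y\|_v$.

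Let $y$ be a solution with $H_K(y)>1$, and write
$|\Lambda_{v,j}(y)|_v=\|y\|_vH_K(y)^{-e_{v,j}}$ with $e_{v,j}\in[0,\infty]$.
Round $\min(e_{v,j},2g+\varepsilon)$ down to a multiple $c_{v,j}$ of
$\varepsilon/(4g|S|)$. Then $\sum c_{v,j}\ge2g+\varepsilon/2$, and only finitely
many arrays $(c_{v,j})$ occur. Fix one of them, and number the forms at each $v$
so that $c_{v,1}\ge c_{v,2}\ge\cdots$.

Let $B_{v,k}$ be the subvariety that Lemma~\ref{lem:scalars} attaches to
$\psi_{v,1},\ldots,\psi_{v,k}$. With $w=\lceil\log H_K(y)\rceil$, the class $y'$
satisfies \eqref{eq:system} on $A^d$ for a fixed $C_0$. The quantity
\eqref{eq:kappa} is
\[
 \frac1{dg}\sum_{v,k}(c_{v,k}-c_{v,k+1})\frac{dk}2
 =\frac1{2g}\sum_{v,k}c_{v,k}>1.
\]
By Theorem~\ref{thm:core}, either $H_K(y)$ is bounded, or $y'$ vanishes on one of
finitely many nonzero abelian subvarieties $A'\subseteq A_\C^d$. In the first
case $y$ lies on one of finitely many lines, by Northcott's theorem.

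The second case is a linear condition on $y$, and we check that it is proper.
Let $q_i:A'\to A_\C$ be the projections. If the condition held for every $y$,
then $\sum_i\vartheta_iq_i^*=0$ on complex cohomology. The $q_i^*$ preserve
rational singular cohomology, and the $\vartheta_i$ are linearly independent
over $\Q$. Thus every $q_i$ would be zero, contrary to $A'\ne0$. This proves the
first assertion.

Suppose now that $\End(A_{\overline K})=\Z$. Every nonzero abelian subvariety of
$A_\C^d$ contains the image of a map $x\mapsto(n_1x,\ldots,n_dx)$ with
$0\ne(n_i)\in\Z^d$. This map pulls $y'$ back to $(\sum_in_i\vartheta_i)y$, which
is nonzero. The second case therefore never occurs, and the solutions lie on
finitely many lines. Moreover no $\Lambda_{v,j}$ vanishes at a nonzero $y\in V$.
If one did, Lemma~\ref{lem:scalars} with $k=1$ and Corollary~\ref{cor:exact}
would make $y'$ vanish on a nonzero abelian subvariety of $A_\C^d$. The left
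side of \eqref{eq:subspace} is thus a positive constant on each of these lines,
and the second assertion follows.
\end{proof}

\section{Katz's $E_2$ and the beta values}\label{sec:applications}

\begin{proof}[Proof of Theorem~\ref{main:E2}]
Let $\phi$ be the Frobenius endomorphism of the reduction and $\alpha$ its unit
eigenvalue, which is algebraic. The unit-root line is the kernel of
$\phi^*-\alpha$. Hence $\Lambda(x_1\omega+x_2\eta)=x_1-\xi x_2$ is a crystalline
form. The second assertion of Theorem~\ref{main:subspace}, applied to
$y=\beta\omega+\eta$, gives
\[
 |\xi-\beta|_v\ge cH_K(1,\beta)^{-2-\varepsilon}\qquad(\beta\in K).
\]
Thus $\xi\notin K$ and $\mu_K(\xi)=2$. If $\xi$ were algebraic, the same
argument over the number field $K(\xi)\subset K_v$ would give a contradiction.
\end{proof}

Fermat Jacobians have many endomorphisms, and the relevant classes can lie in an
exceptional subspace of Theorem~\ref{main:subspace}. For them we use
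Theorem~\ref{thm:core} directly.

\begin{proposition}[Ratios of two algebraic classes]\label{prop:ratio}
Let $\phi$ be an isogeny of $\overline A_v$ to itself, and let
$\eta_1,\eta_2\in V$ be nonzero classes with $\phi^*\eta_1=\xi\eta_2$, where
$\xi\in K_v$. Then either $\xi\in K$ or $\mu_K(\xi)=2$. If one of the two
classes has Hodge type $(1,0)$ on $A_\C$ and the other has type $(0,1)$, then
$\xi$ is transcendental.
\end{proposition}

\begin{proof}
There is a largest abelian subvariety on which $\eta_i$ vanishes, and it is
defined over $K$ by uniqueness. Let $A_i$ be the quotient of $A$ by it. Then
$A_i$ has good reduction at $v$, and $\eta_i$ descends to a class that is
nonzero on every nonzero abelian subvariety of $A_i$. Consequently $\eta_1$ and
$\eta_2$ do not both vanish on any nonzero abelian subvariety of
$A_1\times A_2$.

Let $B$ be the image of $\overline A_v$ in the reduction of $A_1\times A_2$
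under $x\mapsto(\phi x,x)$. It maps onto both factors, so
$2\dim B\ge\dim(A_1\times A_2)$. The class $y_\beta=(\eta_1,-\beta\eta_2)$ pulls
back to $(\xi-\beta)\eta_2$ on $\overline A_v$. Hence
$\|y_\beta|_B\|_v\le C|\xi-\beta|_v$.

Apply Theorem~\ref{thm:core} to this one subvariety, with $c=2+\varepsilon$ and
$w=\lceil\log H_K(1,\beta)\rceil$. Each member of $\Sigma$ kills $y_\beta$ for at
most one $\beta$. The inequality $|\xi-\beta|_v<H_K(1,\beta)^{-2-\varepsilon}$
therefore has only finitely many solutions.

If $\xi$ is algebraic, replace $K$ by $K(\xi)$ and extend the complex embedding.
Then $y_\xi|_B=0$. By Corollary~\ref{cor:exact}, $\eta_1=\xi\eta_2$ on some
nonzero abelian subvariety of $(A_1\times A_2)_\C$. Here $\xi\ne0$, since $\phi$
is an isogeny, so both sides are nonzero. They cannot then have different Hodge
types.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main:beta}]
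For $x\in\Q\cap\Z_p$ the quotient $\Gamma_p(x+1)/\Gamma_p(x)$ is a nonzero
rational number, and $\Gamma_p(x)\Gamma_p(1-x)=\pm1$. Thus $B_p(r,s)$ is
rational if one of $r,s,r+s$ is an integer. Otherwise, up to a rational factor,
we may take $r=i'/M$ and $s=j'/M$, where $M$ is the least common denominator,
$0<i',j'<M$, and $i'+j'\ne M$.

Let $A/\Q$ be the Jacobian of the Fermat curve $x_1^M+x_2^M=1$. It has good
reduction at $p$. The classes
\[
 \eta_{i,j}=\bigl[x_1^{i-1}x_2^{j-M}\,\dd x_1\bigr]
 \qquad(0<i,j<M,\ i+j\ne M)
\]
form a basis of $V$. The Hodge type of $\eta_{i,j}$ is $(1,0)$ if $i+j<M$, and
$(0,1)$ otherwise. Choose $(i,j)$ with $(pi,pj)\equiv(i',j')\pmod M$. Coleman's
formula \cite[Theorem~1.7]{coleman}, as restated in \cite[Section~5]{kashio},
says that the Frobenius endomorphism $\phi$ satisfies
\[
 \phi^*\eta_{i,j}=\frac{a}{B_p(i'/M,j'/M)}\,\eta_{i',j'}
 \qquad\text{with }a\in\Q^\times.
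\]
Proposition~\ref{prop:ratio} gives the first assertion. If $M$ divides $p+1$,
then $(i',j')=(M-i,M-j)$. The two classes have different Hodge types, and the
value is transcendental.

Finally, the reflection formula gives $B_p(1/3,1/3)=\pm\Gamma_p(1/3)^3$. For
$p\equiv3\pmod4$ one has $\Gamma_p(1/2)^2=1$, so
$B_p(1/4,1/4)=\pm\Gamma_p(1/4)^2$.
\end{proof}

\section{Order of choices and effectivity}\label{sec:order}

In the proof of Theorem~\ref{thm:core}, the parameters are fixed in the order
\[
 \text{cocycles, tubes, and polydiscs};\quad \delta;\quad m;\quad
 (Q,R,\Sigma);\quad (y_1,w_1),\ldots,(y_m,w_m);\quad H;\quad F.
\]
The exceptional set $\Sigma$ is determined before any solution is chosen. The
constants of Lemmas~\ref{lem:primitive} and~\ref{lem:count} belong to the fixed
subvarieties $B_{v,k}$, and the solutions enter the first of these lemmas only
through classes of bounded $v$-adic norm. The cutoff $H$ is taken large only
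after all the weights are known.

The argument excludes $m$ solutions whose weights satisfy \eqref{eq:weights}. It
gives no bound for the height of a single solution, which is why $W$ and the
constant $c$ in Theorem~\ref{main:subspace} are ineffective.

\end{document}
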